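\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Open Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Otil}{\tilde{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MM}{\mathrm{MM}}

\title{Dynamic Estimation Against an Adaptive Adversary:\\ Tight Separations from Worst-Case Hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beimel, Kaplan, Mansour, Nissim, Saranurak and Stemmer showed that a dynamic algorithm for an estimation problem can be made to withstand an adaptive adversary at a polynomial cost. They proved such a cost necessary for a problem built from encrypted inputs, using a random oracle. We prove it necessary for a plain graph statistic under a standard worst-case hypothesis, and we determine the cost.

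The problem is to maintain an approximate median, over the vertices of a fully dynamic graph, of the number of walks of length three that start at the vertex. Against an oblivious adversary, updates and queries take $O(\log n)$ time. Against an adaptive adversary, assuming the OMv conjecture, the best query time at update time $n^{\gamma+o(1)}$ is $n^{2-2\gamma\pm o(1)}$, for every $0\le\gamma\le 0.32$. In particular, subpolynomial update time forces queries to be essentially as slow as recomputing from scratch. The gap stays exponential under the much weaker assumption that online vector-matrix-vector products need time $n^{1.72}$ each. A second tight separation, for sparse graphs, follows from the $k$-Cycle hypothesis.

Both lower bounds run an interactive fingerprinting attack inside a worst-case reduction. Precomputed random matrix-vector products take the place of encryption.
\end{abstract}

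\section{Introduction}

Random sampling is the simplest way to track a statistic of a changing input: choose a few items, keep their values up to date, and report the statistic of the sample. The usual analysis assumes an \emph{oblivious} adversary, who fixes all updates in advance. An \emph{adaptive} adversary reads each answer before choosing the next update. It can learn which items were sampled and then make them unrepresentative.

Beimel et al.~\cite{BKM22}, building on Hassidim et al.~\cite{HKM20}, gave a general remedy for \emph{estimation} problems, whose answer is an approximation of a number. About $\sqrt T$ copies of an oblivious algorithm, aggregated with differential privacy, survive $T$ adaptive queries. They also gave the first separations between the two adversaries. Their hard estimation problem asks for averages over encrypted ``boxes''. Its analysis assumes one-way functions, as well as a primitive that they construct from a random oracle.

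This leaves open whether the polynomial overhead is ever needed for an ordinary problem. For \emph{search} problems the answer is now known. Bernstein et al.~\cite{BBF25} proved separations for maximal independent set and maximal clique under fine-grained hypotheses, and Bateni et al.~\cite{BEF23} had earlier studied clustering with oracle access to the metric. The reductions of~\cite{BBF25} use the solution that the algorithm displays: a maximal clique of size two, for example, certifies that an edge is in no triangle. An approximate count displays no such object.

For estimation there are strong attacks on small-space algorithms and sketches, e.g.~\cite{KMNS21,GLW24,CNS24,CS26}. They exploit the fact that the algorithm has discarded most of its input. A dynamic algorithm keeps all of its input and lacks only time. We know of no published time separation for a natural estimation problem with explicit input. This paper gives one, with matching bounds.

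\paragraph{The model.}
We use a word RAM that can draw uniform random integers. The algorithm preprocesses an initial input in polynomial time and then receives polynomially many updates and queries. An adaptive adversary sees the answers and nothing else. The algorithm is \emph{correct} if, against every adversary of the relevant kind, all its answers are valid with probability at least $9/10$. It has update time $t_u\ge1$ and query time $t_q$ if, whenever the adversary makes at most $U$ updates and $Q$ queries, its expected time after preprocessing is at most $Ut_u+Qt_q$. The notation $\Otil$ hides polylogarithmic factors.

\subsection{Our Contributions}

For a constant $0<\eta<1/2$, an \emph{$\eta$-median} of a list of numbers is a number $\mu$ such that at least a $\frac12-\eta$ fraction of the list is $\le\mu$ and at least a $\frac12-\eta$ fraction is $\ge\mu$.

\begin{definition}[The Median Walk Count Problem]
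An unweighted undirected graph on $n$ vertices undergoes edge insertions and deletions. Let $W(x)$ be the number of walks of length three that start at $x$, so that $W=A^3\one$ for the adjacency matrix $A$. A query asks for an $\eta$-median of the $n$ numbers $W(x)$.
\end{definition}

Computing $W$ from scratch takes $O(n^2)$ time. Our main result is the following.

\begin{theorem}\label{thm:main}
The following hold for the median walk count problem.
\begin{enumerate}
\item \textbf{(Oblivious.)} For every constant $\eta$ there is an algorithm against an oblivious adversary with $O(\log n)$ update and query time.
\item \textbf{(Adaptive, upper bound.)} For all constants $\eta$ and $0\le\gamma\le0.32$ there is an algorithm against an adaptive adversary with update time $n^{\gamma+o(1)}$ and query time $n^{2-2\gamma+o(1)}$.
\item \textbf{(Adaptive, lower bound.)} Assume the OMv conjecture. For all constants $0\le\gamma<1/3$ and $\epsilon>0$, no algorithm against an adaptive adversary has update time $n^{\gamma+o(1)}$ and query time $O(n^{2-2\gamma-\epsilon})$, even for $\eta=2/5$.
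\end{enumerate}
\end{theorem}

Thus one of the two operations must take time $n^{1/3-o(1)}$, and in the range of item~2 the optimal trade-off is $t_u^2\,t_q=n^{2\pm o(1)}$. Item~2 is essentially the reduction of~\cite{BKM22}, and the square on $t_u$ comes from its $\sqrt T$. Item~3 says that no other method does better on this problem.

Alman and Vassilevska Williams~\cite{AV26} recently refuted the 3SUM and APSP hypotheses, as well as some hinted variants of OMv. It is therefore worth knowing how much hardness a lower bound really uses. Our reduction saves a large power, so a modest polynomial speedup for OMv would not remove the separation. In the next statement OuMv is the vector-matrix-vector form of OMv (Section~\ref{sec:prelim}), whose trivial cost is $d^2$ per pair of vectors.

\begin{theorem}\label{thm:weak}
If the median walk count problem with $\eta=2/5$ has an algorithm against an adaptive adversary with update and query time $O(n^\epsilon)$, then OuMv in dimension $d$ can be solved in amortized time $d^{1.71+\epsilon+o(1)}$ per pair.
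\end{theorem}

The same technique gives a separation from an offline hypothesis about sparse graphs.

\begin{definition}[The Median Personalized Score Problem]
Fix a constant $\ell$. The input is a static directed graph with at most $m$ vertices, at most $m$ edges and adjacency matrix $A$, together with marked vertices $s_1,\dots,s_K$. Each $s_i$ has its own vertex weights $w_i(\cdot)$, initially zero, and the score $\sum_b (A^\ell)_{s_i,b}\,w_i(b)$. An update sets one weight to an integer of absolute value at most $m^{\ell+1}$. A query asks for an $\eta$-median of the $K$ scores. There are at most $m$ operations, and we measure the total expected time, including preprocessing.
\end{definition}

\begin{theorem}\label{thm:sparse}
The median personalized score problem can be solved in total time $\Otil(m)$ against an oblivious adversary. It can be solved exactly and deterministically in total time $\Otil(Km)$. Assume the $k$-Cycle hypothesis. Then for all constants $0<\gamma<1/6$ and $0<\epsilon<1$ there is an $\ell$ such that, for $K=\lceil m^\gamma\rceil$ and $\eta=2/5$, no algorithm against an adaptive adversary has total time $O(K^{1-\epsilon}m)$.
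\end{theorem}

Here adaptivity cancels the whole benefit of randomization and approximation. Table~\ref{tab:compare} compares these results with earlier separations.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|l|l|}
\hline
Problem & Type & Assumption & Oblivious & Adaptive\\
\hline\hline
List of outputs \cite{BKM22} & search & random oracle & $O(n)$ & $\Omega(n^c)$\\
Average of boxes \cite{BKM22} & estimation & random oracle & $O(n^6)$ total & $\Omega(n^7)$ total\\
Maximal independent set \cite{BBF25} & search & BMM & $\Otil(1)$ & $n^{\omega-2-o(1)}$\\
\hline
Median walk count & estimation & OMv & $O(\log n)$ & $n^{1/3-o(1)}$\\
Median personalized score & estimation & $k$-Cycle & $\Otil(m)$ total & $K^{1-\epsilon}m$ total\\
\hline
\end{tabular}
\caption{Oblivious upper bounds and adaptive lower bounds. Times are per operation unless marked as total. The last two rows are new.}\label{tab:compare}
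\end{table}

Our lower bounds are conditional. They do not settle the question in~\cite{BKM22} on dynamic spanners with optimal stretch and size.

\subsection{Technical Overview}

\paragraph{The obstacle.}
In OuMv we preprocess a Boolean matrix $M$. We then receive a set $u$ of rows and a set $v$ of columns, and must decide whether $M[u,v]$ contains a one. After subsampling we may assume that it contains at most one, the \emph{witness}. Split $u$ into $N$ groups and let $Y_i$ be the sum of the rows in group $i$. We can build a graph in which the walk counts of the $i$-th group of vertices are $\langle Y_i,w\rangle+e_i$ plus a constant, where updates control the vector $w$ and the shifts $e_i$.

The oblivious algorithm computes $Y_i$ for only a few groups. We want to force an adaptive algorithm to work on all of them, and then to profit from that work. But the witness affects one group out of $N$, and an approximate median can safely ignore one group.

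\paragraph{Fingerprinting.}
An interactive fingerprinting code~\cite{HU14,SU15} gives $N$ users random bits $z_i$ with a common secret bias. An algorithm that reports the overwhelming majority, whenever there is one, must correlate with the bits of some users. These users are \emph{accused} and dropped. After $\Otil(N^2)$ rounds a constant fraction has been accused. In~\cite{HU14,SU15,BKM22}, encryption hides the bits of the users that the algorithm does not know, so those users are not accused. We would like to accuse groups that contain no witness, and discard them.

\paragraph{Replacing encryption.}
During preprocessing we compute $Mr$ for many random vectors $r$, called \emph{masks}. Later we can evaluate $\langle Y_i,r\rangle$ quickly without knowing $Y_i$. In each round we take a fresh mask $r$, let $w$ be $r$ with the coordinates in $v$ erased, and set $e_i=z_i-\langle Y_i,r\rangle$. For a group with no witness the erasure changes nothing, so $\langle Y_i,w\rangle+e_i=z_i$. For the group with the witness, in column $b^*$, the algorithm sees $z_i$ only through $z_i-r_{b^*}$, and it never sees $r_{b^*}$. The witness itself thus supplies a key that hides the bit of its group, even from an unbounded algorithm.

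\paragraph{Catching the leak.}
A one-bit key hides $z_i$ only in the rounds where $z_i=r_{b^*}$. An algorithm could use the other rounds to get the witness's group accused. So, for every accused group $i$ and every column $b\in v$, we recompute the correlation over the rounds with $z_i=r_b$. For $b\ne b^*$ these rounds are a random half, and half of the correlation remains. For the witness's group and $b=b^*$, none remains. Hence the witness is either kept or exposed. After $O(\log n)$ repetitions all rows have been handled, at the cost of $\Otil(n^2/N)$ updates and $\Otil(N^2)$ queries.

\paragraph{What is borrowed.}
The score and the distribution of the bias follow Tardos~\cite{Tar08} and Steinke and Ullman~\cite{SU15}; we include a proof of the version we need. Masking with random vectors is the usual self-reduction of linear maps~\cite{BLR93}, and the subsampling is isolation in the style of~\cite{VV86}. The new steps are the use of the unknown witness as a key, and the test that catches the leak.

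\section{Preliminaries}\label{sec:prelim}

Logarithms are base two. Let $\MM(N)$ be the time to multiply two $N\times N$ matrices of $O(\log n)$-bit integers. We use two published bounds~\cite{VXXZ24}: $\MM(N)=\Otil(N^{2.38})$, and an $n^{0.32}\times n$ matrix can be multiplied by an $n\times n$ matrix in time $n^{2+o(1)}$.

\paragraph{Hardness hypotheses.}
In \emph{OuMv} we may preprocess $M\in\{0,1\}^{d\times d}$ in polynomial time. Then $d$ pairs $(u,v)$ of subsets of $[d]$ arrive one by one. For each we must say whether $M[u,v]$ contains a one before seeing the next. The \emph{OMv conjecture} states that multiplying a Boolean $d\times d$ matrix by $d$ online vectors has no $O(d^{3-\epsilon})$-time algorithm for any $\epsilon>0$.

\begin{theorem}[{\cite[Section 2]{HKNS15}}]\label{thm:oumv}
Under the OMv conjecture, for no $\epsilon>0$ can OuMv be solved with error probability at most $1/3$ in total time $O(d^{3-\epsilon})$ after polynomial preprocessing.
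\end{theorem}

The \emph{$k$-Cycle hypothesis}~\cite{AHR19,LV20} states that for every $\epsilon>0$ there is a length $\ell$ such that no randomized algorithm detects a cycle of length $\ell$ in a directed graph with $m$ edges in time $O(m^{2-\epsilon})$.

\begin{fact}[Isolation]\label{fact:iso}
For every set of size $1\le s\le d$ there is an integer $1\le j\le\log d+2$ with the following property. If each element is kept independently with probability $2^{-j}$, then exactly one is kept with probability at least $1/8$.
\end{fact}
\begin{proof}
Choose $q=2^{-j}$ with $1/4<sq\le1/2$. Then $sq(1-q)^{s-1}\ge sq(1-sq)\ge1/8$.
\end{proof}

\paragraph{Differential privacy.}
This is needed only for the upper bound. A randomized map $\A$ on lists is \emph{$(\epsilon,\delta)$-DP} if $\Pr[\A(S)\in E]\le e^\epsilon\Pr[\A(S')\in E]+\delta$ for all events $E$ and all lists $S,S'$ that differ in one entry.

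\begin{theorem}[Composition \cite{DRV10}]\label{thm:comp}
For $\epsilon_0,\delta\in(0,1]$, an adaptive composition of $J$ maps that are each $(\epsilon_0,0)$-DP is $(\epsilon_0\sqrt{2J\ln(1/\delta)}+2J\epsilon_0^2,\ \delta)$-DP.
\end{theorem}

\begin{theorem}[Generalization \cite{DFH15,BNS21}]\label{thm:gen}
Let $\epsilon\in(0,1/3)$, $\delta\in(0,\epsilon/4)$ and $c\ge\epsilon^{-2}\log(2\epsilon/\delta)$. Let $S$ consist of $c$ independent samples from a distribution, and let $h$ be a predicate output by an $(\epsilon,\delta)$-DP map applied to $S$. Except with probability $\delta/\epsilon$, the average of $h$ on $S$ is within $10\epsilon$ of its expectation.
\end{theorem}

\section{Algorithms for the Median Walk Count}\label{sec:upper}

Both algorithms store $A$ and the degrees, and \emph{track} some vertices. For a tracked vertex $s$ we store the row $y_s$ of $A^2$ and the number $W(s)=\sum_b y_s(b)\deg(b)$.

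\begin{lemma}\label{lem:track}
Tracking $s$ takes $O(1)$ time per update of an edge not incident to $s$, and $O(n)$ time per update of an edge incident to $s$.
\end{lemma}
\begin{proof}
Suppose that the edge $\{a,b\}$ is inserted or deleted. If $s\notin\{a,b\}$, then $y_s(b)$ changes by $\pm A_{sa}$, the entry $y_s(a)$ changes by $\pm A_{sb}$, and no other entry changes. Only $\deg(a)$ and $\deg(b)$ change, so two terms of $W(s)$ are affected. If $s=a$, then $y_s$ changes by plus or minus row $b$ of $A$, with a correction in coordinate $a$. We then recompute $W(s)$ from $y_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, item 1]
Track $O(\eta^{-2}\log n)$ independent uniform vertices and answer with the median of their walk counts. For a fixed sequence of operations, Hoeffding's inequality and a union bound show that all answers are valid with high probability. Each update is incident to a given sample with probability $2/n$. By Lemma~\ref{lem:track} it costs $O(1)$ expected time per sample.
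\end{proof}

For item~2 we follow~\cite{BKM22}, with two adjustments. Privacy is spent only at queries, and all samples of a phase are initialized by one matrix product.

\begin{proof}[Proof of Theorem~\ref{thm:main}, item 2]
Work in phases of $\lceil n^{2\gamma}\rceil$ queries. A phase begins by drawing a list $S$ of $c=\Otil(n^\gamma)$ independent uniform vertices and tracking them. Their rows of $A^2$ are the product of a $c\times n$ and an $n\times n$ matrix, which takes time $n^{2+o(1)}$. We charge this to the queries of the previous phase, or to preprocessing.

Let $F(\theta)$ be the fraction of vertices with $W(x)\ge\theta$. A \emph{probe} of $\theta$ picks a uniform entry $s$ of $S$. With probability $1/2$ it returns the indicator of $W(s)\ge\theta$, and otherwise it returns a uniform bit. Its mean is $\frac14+\frac f2$, where $f$ is the fraction of $S$ with $W(s)\ge\theta$. Hence a probe is $(2/c,0)$-DP in $S$, and $O(\eta^{-2}\log n)$ probes estimate $f$ within $\eta/2$ with high probability.

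A query runs a binary search, starting from $F(0)=1$ and $F(n^3)=0$ and comparing each estimate with $1/2$. If all estimates are within $\eta$ of $F$, it ends at a $\theta$ with $F(\theta)\ge\frac12-\eta$ and $F(\theta+1)\le\frac12+\eta$. This $\theta$ is an $\eta$-median.

\emph{Accuracy.} A phase makes $J=\Otil(n^{2\gamma})$ probes. Let $\epsilon=\eta/20$ and let $\delta$ be a sufficiently small inverse polynomial. By Theorem~\ref{thm:comp}, a suitable $c=\Otil(\sqrt J)$ makes the transcript of the phase $(\epsilon,\delta)$-DP in $S$. Each probed predicate ``$W(x)\ge\theta$'' is determined by the transcript and the adversary's coins. By Theorem~\ref{thm:gen}, with high probability $|f-F(\theta)|\le\eta/2$ for all of them.

\emph{Update time.} Fix an update number $t$, a phase and a position $j$ in $S$. Compare the real run with a run in which the $j$-th sample $s_j$ is replaced by an independent copy. The second run has the same distribution as the first and is independent of $s_j$. By privacy,
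\[
\Pr[\text{update $t$ is in this phase and is incident to $s_j$}]\le e^\epsilon\cdot\tfrac2n\cdot\Pr[\text{update $t$ is in this phase}]+\delta.
\]
Summing over the phases gives $O(1/n)$. By Lemma~\ref{lem:track} the expected update time is $O(c)$.
\end{proof}

\section{A Generic Tracing Lemma}\label{sec:trace}

Both lower bounds use one game, played between a \emph{tracer} and a \emph{responder}.

\paragraph{The setting.}
There is a nonnegative integer matrix $Y$ with $N\ge10^5$ rows and $C$ columns, and a set $v$ of columns. Let $s\ge\max(N,C)$ be a size parameter. We say that the \emph{promise} holds if the columns in $v$ are either all zero, or contain exactly one nonzero entry $Y_{i^*b^*}$, which equals~$1$. This entry is the \emph{witness}.

The tracer knows $v$ but not $Y$. In each round it is handed a fresh uniform mask $r\in\{0,1\}^C$ together with $Yr$. The responder is an arbitrary randomized procedure with memory. It may know $Y$ and $v$, but it learns about the masks and the tracer's coins only through the messages that it receives.

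\paragraph{Specifying parameters.}
Let
\[
Z=7000N\lceil3\ln s\rceil,\qquad T=104N(Z+1)=O(N^2\log s),\qquad
P=\Big\{\tfrac{j}{50N^2}:\ j\in\mathbb{Z},\ N^2\le j<49N^2\Big\}.
\]

\paragraph{The tracer.}
Initially every row $i$ is \emph{active} and has score $S_i=0$. A round proceeds as follows.
\begin{enumerate}
\item Draw $p\in P$ with probability proportional to $1/(p(1-p))$. Independently for each active $i$, let $z_i=1$ with probability $p$ and $z_i=0$ otherwise. For all other rows let $z_i=0$.
\item Let $w$ be $r$ with the coordinates in $v$ set to zero, and let $e=z-Yr$. Send $(w,e)$ to the responder and receive a bit $a$.
\item For each active $i$, add $\xi_i=a(z_i-p)$ to $S_i$. If now $S_i\ge Z$, then $i$ is \emph{accused} and stops being active.
\end{enumerate}
The game ends after $T$ rounds, or as soon as at least $N/50$ rows are accused. For each accused $i$ and each $b\in v$, the tracer then computes the \emph{restricted score} $S_{i,b}$. This is the sum of $\xi_i$ over the rounds in which $i$ was active and $z_i=r_b$. A column $b\in v$ is \emph{flagged} if $S_{i,b}<Z/4$ for some accused $i$. The tracer outputs the accused rows and \emph{reports} the first flagged column, if there is one.

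Call the entries of $Yw+e$ the \emph{values} of the round. A responder is \emph{accurate} if it always answers $1$ when at least $0.95N$ values are positive, and always answers $0$ when at most $0.05N$ values are positive.

\begin{lemma}[Tracing]\label{lem:trace}
Suppose that the promise holds.
\begin{enumerate}
\item \textbf{(Progress.)} Against an accurate responder, at least $N/50$ rows are accused with probability at least $1/2$.
\item \textbf{(Safety.)} If there is a witness then, against any responder, the probability that $i^*$ is accused and $b^*$ is not reported is at most $1/s$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Yw+e=z-Y(r-w)$, and $r-w$ is supported on $v$. So the value of row $i$ is $z_i$, except that the value of $i^*$ is $z_{i^*}-r_{b^*}$.

\emph{Progress.} Fix everything that happened before some round, including the responder's memory, and fix the mask $r$ of the round. The message is now a function of $z$. Let $f(z)$ be the probability of the answer $1$, and let $g(p)=\E[f(z)]$ when the active bits have bias $p$.

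Fewer than $0.02N$ rows are inactive. At bias $0.98$, by Hoeffding's inequality, at most $0.025N$ active bits are zero with probability at least $0.99$. In that case at least $0.955N-1\ge0.95N$ values are positive. Hence $g(0.98)\ge0.99$. Similarly $g(0.02)\le0.01$.

Differentiating the product distribution gives
\[
p(1-p)\,g'(p)=\E\Big[f(z)\sum_{i\text{ active}}(z_i-p)\Big].
\]
Also $|g''|\le2N^2$ on $[0,1]$, because $g''$ is a sum of at most $N^2$ expected second differences of $f$. Let $h=1/(50N^2)$, so that $h|P|=0.96$. Summing the Taylor bound $g(p+h)-g(p)\le hg'(p)+h^2N^2$ over $p\in P$ gives
\[
h\sum_{p\in P}g'(p)\ \ge\ 0.98-0.0192\ \ge\ h|P|.
\]
The normalizing constant of the distribution of $p$ is $\Gamma=\sum_{p\in P}1/(p(1-p))\le52|P|$. Therefore the expected increase of $\sum_iS_i$ in the round is
\[
\frac1\Gamma\sum_{p\in P}g'(p)\ \ge\ \frac1{52}.
\]
No score ever exceeds $Z+1$. By optional stopping, the expected number of rounds is at most $52N(Z+1)=T/2$. By Markov's inequality the game ends before round $T$ with probability at least $1/2$, and then at least $N/50$ rows are accused.

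\emph{Safety.} Note that $|\xi_i|\le1$ and $T\le208NZ$, so that $\exp(-Z^2/(32T))\le s^{-3}$.

First consider $S_{i^*,b^*}$, defined by the same sum whether or not $i^*$ is accused. Take a round in which $i^*$ is active. Condition on the past, on $p$, on the bits $z_i$ with $i\ne i^*$, on the bits $r_b$ with $b\ne b^*$, and on the difference $D=z_{i^*}-r_{b^*}$. This determines the message. Indeed, $w$ and the entries $e_i$ with $i\ne i^*$ involve neither $z_{i^*}$ nor $r_{b^*}$, while
\[
e_{i^*}=D-\sum_{b\ne b^*}Y_{i^*b}\,r_b .
\]
Hence $a$ is conditionally independent of $z_{i^*}$. If $D\ne0$, the round adds nothing to $S_{i^*,b^*}$. If $D=0$, then $(z_{i^*},r_{b^*})$ is $(1,1)$ or $(0,0)$, with odds $p$ to $1-p$, so $\xi_{i^*}$ has conditional mean zero. Thus $S_{i^*,b^*}$ is a martingale, and Azuma's inequality gives
\[
\Pr[S_{i^*,b^*}\ge Z/4]\le\exp(-Z^2/(32T))\le s^{-3}.
\]

Next fix a row $i$ and a column $b\in v\setminus\{b^*\}$. Column $b$ of $Y$ is zero and $w_b=0$, so the bits $r_b$ affect no message, no answer and no score $S_i$. Condition on all the other randomness of the game. The events $z_i=r_b$ are then independent across rounds, and each has probability $1/2$. If $i$ is accused, $S_{i,b}$ has conditional mean $S_i/2\ge Z/2$. By Hoeffding's inequality it is below $Z/4$ with probability at most $\exp(-Z^2/(8T))\le s^{-3}$.

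These are at most $NC\le s^2$ bad events. If none occurs, then no column other than $b^*$ is flagged, and $b^*$ is flagged whenever $i^*$ is accused.
\end{proof}

\paragraph{Running time.}
Rejection sampling draws $p$ in constant expected time, so a round takes $O(N+C)$ expected time. The indicator of $z_i=r_b$ equals $(1-z_i)+(2z_i-1)r_b$. After scaling by $50N^2$, all restricted scores are therefore obtained from one product of an $N\times T$ and a $T\times|v|$ integer matrix. Splitting into $N\times N$ blocks, this takes time
\begin{equation}\label{eq:time}
\Otil\big((N+|v|)\cdot\MM(N)\big).
\end{equation}

\section{An Impossibility Result for the Median Walk Count}\label{sec:lower}

\begin{theorem}\label{thm:reduction}
Let $\A$ solve the median walk count problem with $\eta=2/5$ against an adaptive adversary. Let $d$ and $N$ be powers of two with $10^5\le N\le d^{1/3}$, and let $t_u,t_q$ be the times of $\A$ on graphs with $508d$ vertices. Then OuMv in dimension $d$ can be solved with error probability at most $1/3$ in amortized time
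\[
\Otil\Big(t_u\cdot\frac{d^2}{N}+t_q\cdot N^2+d\cdot\MM(N)\Big)
\]
per pair, after polynomial preprocessing.
\end{theorem}

We first build a graph on which $\A$ acts as a responder, and then use the tracer to search for a witness.

\subsection{The graph}

Let $M$ be the OuMv matrix. Put $k=d/N$ and $g=500k$. The graph has the following parts.
\begin{itemize}
\item \textbf{Rows and columns.} There are vertices $a,\bar a$ for every row and $b,\bar b$ for every column of $M$. If $M_{ab}=1$ we include the edges $ab$ and $\bar a\bar b$. Otherwise we include $a\bar b$ and $\bar ab$. This bipartite graph is $d$-regular and never changes.
\item \textbf{Pendants.} Every column vertex $b$ has a private pendant vertex. The edge between them will be present exactly when $w_b=1$.
\item \textbf{Twins.} For each $i\in[N]$ there is a set $X_i$ of $g$ \emph{twins}, all permanently adjacent to a \emph{hub} $h_i$.
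\item \textbf{Tokens.} There are $d$ \emph{filler} vertices. Each hub owns $k$ \emph{tokens} of worth $d$ and one token of each worth $1,2,4,\dots,d/2$. A token of worth $c$ is permanently adjacent to $c-1$ fillers, so it has degree $c$ when joined to its hub. Every integer in $[0,kd+1]$ is the total worth of some set of the hub's tokens.
\end{itemize}
There are $500d$ twins and $7d+N(1+\log d)\le8d$ other vertices. Add isolated vertices to reach $n=508d$. More than $98\%$ of the vertices are twins.

Let $R_1,\dots,R_N$ be disjoint sets of rows, all of the same size $k'$ with $1\le k'\le k$. Define $Y_{ib}=\sum_{a\in R_i}M_{ab}$. Join every twin in $X_i$ to exactly the row vertices $a\in R_i$. A message $(w,e)$ of the tracer satisfies $-kd\le e_i\le1$. To \emph{install} it, set the pendant edges according to $w$, and join $h_i$ to a canonical set of tokens of total worth $kd+e_i$.

\begin{lemma}\label{lem:graph}
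Let $\theta=g(k'+1)^2+k'd^2+kd+1$. Once $(w,e)$ is installed, every $x\in X_i$ has
\[
W(x)=\theta-1+(Yw+e)_i.
\]
\end{lemma}
\begin{proof}
The number $W(x)$ is the sum of $\deg(y)$ over all walks of length two from $x$ to a vertex $y$. The twin $x$ has $k'+1$ neighbors, namely $R_i$ and $h_i$. Each of them is adjacent to $g$ twins of degree $k'+1$, and these walks contribute $g(k'+1)^2$. A row $a\in R_i$ also has $d$ column neighbors, of total degree $d^2+\sum_bM_{ab}w_b$. Together these contribute $k'd^2+(Yw)_i$. The tokens at $h_i$ contribute $kd+e_i$.
\end{proof}

\paragraph{The responder.}
On a message $(w,e)$, the responder installs it, changing the edges that differ in a fixed order. It then queries $\A$ and answers $1$ if the returned number is at least $\theta$.

If at least $0.95N$ values are positive, then more than $93\%$ of the vertices have $W\ge\theta$, so every $\frac25$-median is at least $\theta$. If at most $0.05N$ values are positive, then fewer than $7\%$ of the vertices have $W\ge\theta$, so every $\frac25$-median is below $\theta$. Hence the responder is accurate as long as $\A$ gives valid answers.

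\paragraph{The cost of a game.}
We use $C=s=d$. Changing the sets $R_i$ takes $O(gd)=O(d^2/N)$ updates. Installing a message takes at most $d+N(k+\log d)=O(d)$ updates. Since $T=\Otil(N^2)$ and $N^3\le d$, a game takes $\Otil(d^2/N)$ updates and $\Otil(N^2)$ queries. If $Mr$ has been precomputed, then $(Yr)_i=\sum_{a\in R_i}(Mr)_a$ gives $Yr$ in time $O(d)$. With~\eqref{eq:time}, the time spent outside $\A$ is $\Otil(d^2/N+d\cdot\MM(N))$.

\subsection{The reduction}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
During preprocessing, build the permanent part of the graph and start one instance of $\A$ on it. Also draw one independent mask $r$ for every round of every game below, and compute $Mr$. There are polynomially many masks, and each is used at most once.

A \emph{search} on sets $u'\subseteq u$ and $v'\subseteq v$ starts with $R=u'$ and runs $400\log d$ stages. A stage does the following.
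\begin{enumerate}
\item Remove $|R|\bmod N$ rows from $R$ and inspect their entries in $v$ directly. If $R$ is now empty, end the search.
\item Split $R$ into equal sets $R_1,\dots,R_N$, and play the game with the resulting $Y$ and the column set~$v'$.
\item If a column is reported, inspect its entries in $u$ directly.
\item Remove $R_i$ from $R$ for every accused $i$.
\end{enumerate}
On a pair $(u,v)$, we do the following $O(\log d)$ times for all $1\le j,j'\le\log d+2$. Form $u'$ by keeping each row of $u$ with probability $2^{-j}$, form $v'$ by keeping each column of $v$ with probability $2^{-j'}$, and run a search. We answer yes if some inspection finds a one in $M[u,v]$, and no otherwise.

\emph{Time.} Each pair causes $O(\log^4d)$ stages, and the inspections in a stage take time $O(Nd)$. The cost of a game therefore gives the stated bound in expectation. The reduction learns only the answers of $\A$, so it is a legal adaptive adversary.

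\emph{Correctness.} A yes answer is always right. To bound the other error, consider an \emph{ideal} execution in which each invalid answer of $\A$ is replaced by the true median. The true median depends only on the current graph. So the ideal responder still sees nothing but the messages, and it is always accurate. The real and ideal executions agree with probability at least $9/10$.

Consider a search in the ideal execution such that $M[u',v']$ contains exactly one one. The promise then holds in every stage. The masks of a stage are independent of all earlier events, so Lemma~\ref{lem:trace} applies conditionally on the past. By progress, each stage shrinks $R$ by a factor $49/50$ with conditional probability at least $1/2$. More than $50\ln d$ such stages empty $R$, and with probability $1-o(1)$ this happens within $400\log d$ stages. So the row of the witness is eventually removed. If it is removed in step~1, it is inspected. If it is removed in step~4, then by safety its column was inspected in step~3, except with total probability $O(\log d/d)$. Thus the search finds the witness with probability $1-o(1)$.

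Now suppose that $M[u,v]$ contains a one. Apply Fact~\ref{fact:iso} to the rows of $u$ that have a one in $v$. Then apply it to the columns of $v$ in which the surviving row has a one. For a suitable pair $(j,j')$, with probability at least $1/64$ the matrix $M[u',v']$ contains exactly one one. The $O(\log d)$ repetitions bring the failure probability below $d^{-2}$ per pair, and hence below $1/d$ overall.

Finally, stop the algorithm if it exceeds ten times its expected time bound. The total error probability is at most $1/10+1/d+1/10<1/3$.
\end{proof}

By padding $M$ we may always take $d$ to be a power of two.

\begin{proof}[Proof of Theorem~\ref{thm:main}, item 3]
Suppose that such an algorithm exists. Let $\kappa=\min\{\epsilon/4,\ 1/3-\gamma\}$, and apply Theorem~\ref{thm:reduction} with $N=\Theta(d^{\gamma+\kappa})$. The time per pair is at most
\[
d^{2-\kappa+o(1)}+d^{2-\epsilon/2+o(1)}+d^{1+2.38/3+o(1)}.
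\]
All three exponents are below $2$, which contradicts Theorem~\ref{thm:oumv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Take $N=\Theta(d^{0.29})$. Up to polylogarithmic factors, the three terms in Theorem~\ref{thm:reduction} are $d^{1.71+\epsilon}$, $d^{0.58+\epsilon}$ and $d^{1.6902}$.
\end{proof}

\begin{remark}
The update budget of the reduction exceeds $d^2$. The lower bound therefore also holds for algorithms that start from the empty graph and amortize over all insertions.
\end{remark}

\begin{remark}
The reduction needs only one bit per query: whether more than $90\%$ or fewer than $10\%$ of the vertices have $W(x)\ge\theta$. The lower bound thus also applies to the multiplicative notion of estimation in~\cite{BKM22}, for the function $n+|\{x:W(x)\ge\theta\}|$ and any ratio below $1.7$. Against an oblivious adversary, the sample of Section~\ref{sec:upper} approximates this function within any constant ratio above one.
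\end{remark}

\begin{question}
What is the best adaptive update time for the median walk count when queries must take polylogarithmic time? Theorem~\ref{thm:main} gives the lower bound $n^{1/3-o(1)}$, and our trade-off does not reach this regime.
\end{question}

\section{A Separation Result for Sparse Graphs}\label{sec:sparse}

We now prove Theorem~\ref{thm:sparse}. The row of $A^\ell$ for one marked vertex takes $O(m)$ time to compute, since $\ell$ is constant. After that, its score can be maintained in $\Otil(1)$ time per update. Doing this for all marked vertices, with the scores in a search tree, gives the exact algorithm. Doing it for $O(\eta^{-2}\log m)$ random marked vertices gives the oblivious algorithm.

For the lower bound, fix $\gamma$ and $\epsilon$. Suppose that for every $\ell$ some algorithm $\A$ against an adaptive adversary has total time $O(K^{1-\epsilon}m)$. Let $H$ be a directed graph with $m_0$ edges and no isolated vertices, in which we seek a cycle of length $\ell$. Put $m=5m_0$ and $K=\lceil m^\gamma\rceil$. We use the game with $N=K$ and $s=m$.

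\paragraph{Isolating a cycle.}
A \emph{trial} begins with color coding~\cite{AYZ95}. Color the vertices uniformly with $\mathbb{Z}_\ell$, and keep only the edges that go from a color $c$ to the color $c+1$. For each color, pick a uniform integer $1\le j\le\log(2m_0)+2$ and keep each vertex of that color with probability $2^{-j}$. Call the trial \emph{good} if exactly one cycle of length $\ell$ remains.

Suppose that $H$ has such a cycle. It survives the coloring with probability at least $\ell^{-\ell}$. Apply Fact~\ref{fact:iso} color by color, each time to the vertices of that color that still lie on a cycle of length $\ell$. This shows that a trial is good with probability $\Omega(\log^{-\ell}m)$, so polylogarithmically many trials suffice.

\paragraph{The graph.}
Split each remaining vertex $x$ of color $0$ into $x^{\rm out}$, which keeps the outgoing edges, and $x^{\rm in}$, which keeps the incoming edges. Let $c(x,y)$ be the number of walks of length $\ell$ from $x^{\rm out}$ to $y^{\rm in}$. Then $c(x,x)$ is the number of remaining cycles of length $\ell$ through $x$. Add a path $q_1\to\dots\to q_\ell$ and an edge from every $x^{\rm out}$ to $q_1$. The resulting graph $G$ has at most $m$ vertices and at most $m$ edges when $m_0$ is large.

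Partition the vertices of color $0$ into $\Otil(K^3)$ \emph{blocks}, each of size at most $\lfloor m_0/(KT)\rfloor$. The blocks are handled separately.

\paragraph{The game on a batch.}
Let $x_1,\dots,x_K$ be distinct vertices of a block $B$. The columns of the game are the pairs $(i,y)\in[K]\times B$. Row $i$ of $Y$ has the entry $c(x_i,y)$ in column $(i,y)$ for each $y\in B$, and is zero elsewhere. Let $v=\{(i,x_i):i\in[K]\}$. In a good trial the promise holds, and a witness corresponds to the vertex of color $0$ on the cycle.

The responder starts a fresh copy of $\A$ on $G$, with marked vertices $x_1^{\rm out},\dots,x_K^{\rm out}$. On a message $(w,e)$ it sets $w_i(y^{\rm in})=w_{(i,y)}$ and $w_i(q_\ell)=e_i$. The $K$ personalized scores are then exactly the values $Yw+e$. It queries $\A$ and answers $1$ if the returned number is at least $1$. The game makes at most $T(K|B|+K+1)\le m$ operations. The responder is accurate unless $\A$ errs, so with probability at least $1/2-1/10=2/5$ the game accuses at least $K/50$ rows.

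\paragraph{Processing a block.}
Keep a \emph{pool}, initially $B$, and make $\lceil250\ln m\rceil$ passes. A pass does the following.
\begin{enumerate}
\item Split the pool into batches of $K$ vertices. For each of the fewer than $K$ leftover vertices $x$, compute $c(x,x)$ directly in time $O(m)$, and remove $x$ from the pool.
\item Draw $T$ fresh masks in $\{0,1\}^{[K]\times B}$. For each mask $r$ and each $i\in[K]$, compute $\sum_{y\in B}c(x,y)\,r_{(i,y)}$ for all $x\in B$ at once. This takes $\ell$ sparse matrix-vector products, and provides $Yr$ for every batch.
\item Play the game on each batch, using the same $T$ masks for all batches. If a column $(i,x_i)$ is reported, compute $c(x_i,x_i)$ directly. Remove the accused vertices from the pool.
\end{enumerate}
We announce a cycle if a direct computation finds $c(x,x)>0$. Such an announcement is always right.

\paragraph{Correctness.}
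Consider a good trial. The batches of a pass are fixed before its masks are drawn, and every game has its own copy of $\A$. So Lemma~\ref{lem:trace} applies to each game separately, even though the games share masks. By linearity of expectation, a pass multiplies the expected size of the pool by at most $1-\frac25\cdot\frac1{50}=1-\frac1{125}$. The pool is therefore empty at the end, except with probability $1/m$.

The vertex of color $0$ on the cycle takes part in at most one game per pass. Safety holds against any responder, including one that errs. Hence, except with probability $O(\log m/m)$, this vertex is examined directly when it leaves the pool, and the cycle is found.

\paragraph{Running time.}
Steps 1 and 2 take time $\Otil(K^3m)$ per block and pass, which is $\Otil(K^6m)$ in total. There are $\Otil(m/K)$ games. Each takes expected time $O(K^{1-\epsilon}m)$ inside $\A$ and $\Otil(m)$ outside it; here the restricted scores can be computed naively in time $O(K^2T)$. The total expected time is
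\[
\Otil\big(m^{1+6\gamma}+m^{2-\gamma\epsilon}\big).
\]
This is $O(m_0^{2-\epsilon'})$ for $\epsilon'=\frac12\min\{1-6\gamma,\ \gamma\epsilon\}>0$, which does not depend on $\ell$. Stopping at a constant multiple of the expected time contradicts the $k$-Cycle hypothesis, and Theorem~\ref{thm:sparse} follows. \qed

\end{document}
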